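\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{note}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\def\eps{\epsilon}
\def\Prob#1{\mathbf{Pr}\left(#1\right)}

\begin{document}

\title{Sequential Sampling and the Failure of the Triangle\\
and Bubble Conditions in Low Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The triangle condition for percolation and the bubble condition for
self-avoiding walk are the standard criteria for mean-field critical behavior.
They are expected to fail below the upper critical dimensions, which are six and
four respectively. We prove that they do. The critical triangle diagram of bond
percolation on $\Z^d$ is infinite for $3\le d\le 5$, and the critical bubble
diagram of self-avoiding walk on $\Z^3$ is infinite. The cases $d=4,5$ for
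percolation and $d=3$ for the walk appear to be new. We show that a finite
diagram would supply a sequential sampler with independent steps and arbitrarily
small error per step, and that in low dimensions the displacement rules out such
a sampler. The upper critical dimensions themselves are not covered.
\end{abstract}

\section{Introduction}

Many results on critical lattice models begin by assuming that a certain
convolution of the two-point function is finite. Two such assumptions are the
triangle condition of Aizenman and Newman~\cite{AN} and the bubble condition for
self-avoiding walk~\cite{BFF,MS}. This paper concerns the dimensions in which
they are false.

Both models live on the nearest-neighbor lattice $\Z^d$. By a \emph{path} we
always mean a directed self-avoiding path, and $|\pi|$ is its number of edges.
For bond percolation, let $\tau_p(x)$ be the probability that an open path joins
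$0$ to $x$, let $p_c$ be the critical probability, and put $s=3$. For
self-avoiding walk, let $\tau_p(x)=\sum_{\pi:0\to x}p^{|\pi|}$, let $p_c$ be the
reciprocal of the connective constant, and put $s=2$. In both cases write
$\tau=\tau_{p_c}$, and let
\[
D=\tau*\dots*\tau\qquad(s\text{ factors}).
\]
The triangle condition, or the bubble condition, is the statement $D(0)<\infty$.
For $p<p_c$, the susceptibility $\chi$ and the correlation length $\xi$ of order
two are given by
\[
\chi(p)=\sum_x\tau_p(x),\qquad
\xi(p)^2=\frac1{\chi(p)}\sum_x|x|^2\tau_p(x).
\]

The expected picture is that $D(0)<\infty$ exactly when $d>2s$. The classical
results on its two halves are as follows.
\begin{description}
\item[High dimensions:] The lace expansion gives the bubble condition for
$d\ge5$~\cite{HS92}. It gives the triangle condition for $d\ge11$, and for
sufficiently spread-out models when $d>6$~\cite{HS90,FH}.
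\item[Low dimensions:] The Hammersley--Simon--Lieb bound
$\sum_{|x|_1=r}\tau(x)\ge1$ forces $D(0)=\infty$ when $d\le s$. To our knowledge
the range $s<d<2s$ has remained open. It consists of percolation on $\Z^4$ and
$\Z^5$ and self-avoiding walk on $\Z^3$.
\end{description}

Our argument resembles the negative examples for sequential importance sampling of
Bez\'akov\'a, Sinclair, \v{S}tefankovi\v{c} and Vigoda~\cite{BSSV}. They compare
a sequential sampler with its target one step at a time, dominate by independent
steps, and obtain a set to which the two laws give very different mass. Our
comparison runs in the opposite direction. Our sampler builds a long connection by
appending independent pieces, so its displacement is diffusive. If $D(0)<\infty$,
the pieces can be designed so that each proposed step is rejected with
probability at most $\eps$. The true displacement is then nearly diffusive too.
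But when $d<2s$, a finite diagram makes the true displacement typically much
larger than diffusive.

\begin{note}
The differential inequalities of \cite{AN,BFF} join two pieces across one edge.
They bound the acceptance probability below by a constant, which is not enough
here. Adding long edges to the lattice would bring this probability close to
$1$, but the new model would not be dominated by the critical one. We instead
\emph{suppress} a small proportion of certain long, rare paths that are already
present. Restoring them has the effect of adding long edges, and it ends at the
original model.
\end{note}

Our main result covers the whole open range.

\begin{theorem}\label{thm:main}
For bond percolation on $\Z^d$ with $3\le d\le5$,
\[
\sum_{x,y}\tau(x)\tau(y-x)\tau(y)=\infty .
\]
For self-avoiding walk on $\Z^3$, $\sum_x\tau(x)^2=\infty$.
\end{theorem}

It follows from a statement that needs no upper bound on the dimension and no
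small parameter.

\begin{theorem}\label{thm:diffusive}
Let $d\ge3$, and suppose that $D(0)<\infty$ for either model. For every
$\delta>0$ there is a constant $C$ such that
\[
\xi(p)^2\le C\chi(p)^{1+\delta}\qquad\text{for }p_c/2\le p<p_c .
\]
\end{theorem}

By Young's inequality, Theorem~\ref{thm:main} gives
$\sum_x\tau(x)^{3/2}=\infty$ for percolation with $3\le d\le5$. Suppose that
$\tau(x)=|x|^{2-d-\eta+o(1)}$ for some exponent $\eta$. The classical bound is
$\eta\le1$. We obtain $\eta\le2/3$ and $\eta\le1/3$ for percolation on $\Z^4$ and
$\Z^5$, and $\eta\le1/2$ for the walk on $\Z^3$.

The closest earlier results are these. Chayes and Chayes~\cite{CC} and
Tasaki~\cite{Tasaki} showed that the percolation exponents cannot all take their
mean-field values when $d<6$. This does not refute the triangle condition, whose
known consequences~\cite{AN,BA} do not include the mean-field value of the
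correlation length exponent. Duminil-Copin and Panis~\cite{DPIsing} proved that
the Ising bubble diagram diverges for $d=3,4$. Their proof uses reflection
positivity, which is not available for our models.

We borrow several techniques. Matching upper and lower differential
inequalities, with a diagram as the error, go back to \cite{AN,BFF}. Comparisons
of the two-point function with an effective random walk are developed in
\cite{DPperc,DMPS} for high-dimensional models with a small parameter. Penalizing
a local pattern is in the spirit of Kesten~\cite{Kesten} and of Aizenman and
Grimmett~\cite{AG}. The use of P\'olya's urn to spread out a random path is taken
from~\cite{LP}. The new ingredient is a choice of pattern that turns mere
finiteness of the diagram into a small parameter.

Two limitations should be stated. The loss of $\delta$ in
Theorem~\ref{thm:diffusive} prevents us from treating $d=2s$. Also, we obtain no
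rate of divergence, and we do not show that the susceptibility exponent exceeds
its mean-field value.

Section~\ref{sec:prelim} contains three short lemmas. In Section~\ref{sec:main}
we define the sampler and prove both theorems, checking the necessary estimates
first for the walk and then for percolation.

\section{Preliminaries}\label{sec:prelim}

We write $|x|$, $|x|_1$ and $\|x\|$ for the Euclidean, $\ell^1$ and supremum
norms, and $\Lambda_j=\{x\in\Z^d:\|x\|\le j\}$. The following facts are standard.
\begin{enumerate}[(F1)]
\item For $p<p_c$, the size of the percolation cluster of the origin has finite
moments of all orders. For the walk, $\sum_\pi|\pi|^jp^{|\pi|}<\infty$ for every
$j$, where $\pi$ ranges over paths from $0$. In both models $\chi(p)\to\infty$ as
$p\uparrow p_c$. See \cite{Grimmett,MS}.
\item If $D(0)<\infty$, then $\|\tau\|_2<\infty$, $D$ is bounded, and $D(x)\to0$
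as $|x|\to\infty$. For the walk this follows from Cauchy--Schwarz. For
percolation it is the implication from the triangle condition to the open
triangle condition~\cite{BA,Kozma}.
\item For increasing events in a product of Bernoulli variables, the Harris
inequality says $\Prob{E\cap E'}\ge\Prob{E}\Prob{E'}$. If the events have finite
witnesses, the BK inequality says that they occur with disjoint witnesses with
probability at most $\Prob{E}\Prob{E'}$. See \cite{Grimmett}.
\end{enumerate}

The first lemma supplies the separating set. It says that a finite diagram keeps
the true displacement out of small balls.

\begin{lemma}\label{lem:separate}
If $D(0)<\infty$, then there is a constant $C$ such that
$\chi(p)^s\le C(1+\xi(p))^d$ for all $p<p_c$.
\end{lemma}

\begin{proof}
Let $X$ be the sum of $s$ independent variables with law $\tau_p/\chi(p)$. These
have mean zero, so $X$ lies in $S=\{x:|x|^2\le2s\,\xi(p)^2\}$ with probability at
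least $1/2$. Since $\tau_p\le\tau$, each point has probability at most
$\sup D/\chi(p)^s$. Hence $\chi(p)^s\le2|S|\sup D$.
\end{proof}

The second lemma turns a comparison at each step into a bound on the
displacement. In it, $G_\lambda$ is the weight of a piece as a function of its
displacement. Lowering $\lambda$ joins pieces together, and the new connections
have true weight $-G'_\lambda$, where the prime denotes the derivative in
$\lambda$. The sampler instead proposes two independent pieces, with weight
$\kappa\,G_\lambda*G_\lambda$. Condition~\eqref{eq:upper} says that the proposal
dominates the truth. Condition~\eqref{eq:lower} says that it is accepted with
probability at least $1-\eps$.

\begin{lemma}\label{lem:sampler}
Let $\kappa,\lambda_0,m_*>0$ and $0<\eps<1$. For $0\le\lambda\le\lambda_0$, let
$G_\lambda:\Z^d\to[0,\infty)$ be even in $x$ and nonincreasing in $\lambda$.
Suppose that
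\[
m(\lambda)=\sum_xG_\lambda(x),\qquad F(\lambda)=\sum_x|x|^2G_\lambda(x)
\]
are finite, positive and continuously differentiable term by term. Assume that
\begin{align}
-G'_\lambda&\le\kappa\,G_\lambda*G_\lambda,\label{eq:upper}\\
-m'&\ge(1-\eps)\kappa m^2\quad\text{whenever }m\ge m_*.\label{eq:lower}
\end{align}
Then $m(\lambda_0)\le\max\{m_*,1/((1-\eps)\kappa\lambda_0)\}$ and
\[
F(0)\le e^{2\kappa\lambda_0m_*}F(\lambda_0)\max\{1,m(0)/m_*\}^{2/(1-\eps)}.
\]
\end{lemma}

\begin{proof}
Since $G_\lambda$ is even, \eqref{eq:upper} gives $-F'\le2\kappa Fm$. Let
$\lambda_*$ be the largest $\lambda$ with $m(\lambda)\ge m_*$, or $0$ if there is
none. On $(0,\lambda_*)$ we have
\[
(1/m)'\ge(1-\eps)\kappa,\qquad
-(\log F)'\le2\kappa m\le-\frac{2}{1-\eps}(\log m)'.
\]
On $(\lambda_*,\lambda_0]$ we have $m<m_*$, and so $-(\log F)'\le2\kappa m_*$.
Both claims follow by integration.
\end{proof}

The last lemma provides the two arms of our pattern. We call the last vertex of a
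path $A$ its \emph{tip}, and write $A^\circ$ for the set of its other vertices.
It is important that $k$ below does not depend on $\alpha$.

\begin{lemma}\label{lem:arms}
Let $d\ge3$ and $D(0)<\infty$. There is an integer $k\ge1$ such that, for every
$\alpha>0$, there are paths $A,A'$ from $0$, of a common length $n\ge2$ and with
tips $t,t'$, that have the following properties.
\begin{enumerate}[(i)]
\item For all signs $\sigma,\sigma'$, the reversal of $\sigma'A'$ followed by
$\sigma A$ is a path in which no two nonconsecutive vertices are adjacent.
\item Let $R=A^\circ-t$ and $R'=(A')^\circ-t'$. The sets $\Lambda_j\setminus R$
and $\Lambda_j\setminus R'$ are connected for all $j\ge1$, and
\[
\sum_{x\in R\setminus\Lambda_k}\tau(x)\le\frac18,\qquad
\sum_{x\in R'\setminus\Lambda_k}\tau(x)\le\frac18 .
\]
\item For both signs and all $e\in\Z^d$ with $|e|\le1$,
\[
\sum_{x\in\pm A'}\tau(t-x)\le\alpha,\qquad
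\sum_{x\in\pm A}\tau(t'-x)\le\alpha,\qquad
D(t\pm t'+e)\le\alpha .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Call the sum of the coordinates of a vertex its \emph{level}. Let
$r_0=0,r_1,\dots$ be P\'olya's urn: from $r_i$, step by $e_j$ with probability
$(r_i\cdot e_j+1)/(i+d)$. Then $r_i$ is uniform on the
$N_i=\binom{i+d-1}{d-1}\ge i^2/2$ nonnegative vectors of level $i$.

Let $A$ take two steps $e_1$, and then the first $\ell$ steps of the urn in
reverse order. Thus $n=\ell+2$, $t=2e_1+r_\ell$, and
\[
R=\{-r_1,\dots,-r_\ell,\ -r_\ell-e_1,\ -r_\ell-2e_1\}.
\]
Let $A'$ be the image of an independent copy of $A$ under the rotation
$e_1\mapsto e_2$, $e_2\mapsto-e_1$.

The level increases at every step of $A$. Also
\[
A\subset\{0,e_1\}\cup\{x_1\ge2,\,x_2\ge0\},\qquad
A'\subset\{0,e_2\}\cup\{x_2\ge2,\,x_1\le0\}.
\]
These facts give (i).

The set $R$ has at most one vertex on each level, and its levels are negative.
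Take a vertex of $\Lambda_j\setminus R$ other than $(j,\dots,j)$. If two of its
coordinates are below $j$, it has two neighbors in $\Lambda_j$ on the next level,
and one of them is outside $R$. Otherwise its level is at least $(d-2)j$, so its
neighbor in $\Lambda_j$ on the next level is outside $R$. Hence every vertex of
$\Lambda_j\setminus R$ is connected to $(j,\dots,j)$. The same argument, rotated,
applies to $R'$.

By Cauchy--Schwarz, each sum in (ii) has expectation at most
\[
\|\tau\|_2\Big(\sum_{i>k}N_i^{-1}\Big)^{1/2}+2\|\tau\|_2N_\ell^{-1/2}
\le\|\tau\|_2\big(\sqrt{2/k}+3/\ell\big).
\]
Fix $k$ so that this is at most $1/50$ for large $\ell$. By Markov's inequality,
both bounds in (ii) then hold with probability at least $1/2$.

Finally, $t$ is uniform on $N_\ell$ points and is independent of $A'$. For all
$x$ and $L$,
\[
\mathbf{E}\,\tau(t-x)\le\frac{|\Lambda_L|\,\|\tau\|_2}{N_\ell}
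+\frac{\|\tau\mathbf 1_{\Z^d\setminus\Lambda_L}\|_2}{\sqrt{N_\ell}} .
\]
Sum over the $n+1$ vertices of $\pm A'$, and let $\ell\to\infty$ and then
$L\to\infty$. The first sum in (iii) has expectation tending to $0$, and by
symmetry so does the second. The expectation of $D(t\pm t'+e)$ tends to $0$ by
(F2). So for large $\ell$ all the properties hold together with positive
probability.
\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

Assume from now on that $d\ge3$ and $D(0)<\infty$. Fix $\alpha>0$, to be chosen
later, and take the arms from Lemma~\ref{lem:arms}. Throughout,
$p_c/2\le p<p_c$ and $0\le\lambda\le1/2$. Constants denoted by $C$ may depend on
the arms, but never on $p$ or $\lambda$.

A \emph{wire} with center $c\in\Z^d$ is a path that runs along $c+\sigma'A'$ from
its tip to $c$, and then along $c+\sigma A$ to its tip. There are four wires with
each center. The \emph{interior} of a wire consists of its vertices other than
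the two ends. A path \emph{contains} a wire if the wire is a consecutive subpath
with the same direction. We assign a \emph{weight} to each family of paths as
follows.

\begin{description}
\item[Self-avoiding walk:] The weight of a family is the sum over its members of
$p^{|\pi|}(1-\lambda)^{N(\pi)}$, where $N(\pi)$ is the number of wires contained
in $\pi$. Put $\kappa=p^{2n}$.
\item[Percolation:] The \emph{side edges} of a wire are the edges outside the
wire that have an endpoint in its interior. A wire is \emph{bare} if its edges
are open and its side edges are closed. By Lemma~\ref{lem:arms}(i), this has
probability
\[
\kappa=p^{2n}(1-p)^{(2n-1)(2d-2)}
\]
for every wire. Mark each wire with probability $\lambda$, independently of
everything else. A wire is \emph{blocked} if it is bare and marked. A path is
\emph{valid} if it is open and contains no blocked wire. The weight of a family
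is the probability that some member is valid.
\end{description}
In both models $1/C\le\kappa\le1$. Let $H(y)$ be the weight of all paths from $0$
to $y$, and let $h=\sum_yH(y)$. Then $H\le\tau_p\le\tau$, and $H=\tau_p$ when
$\lambda=0$.

A \emph{piece from $u$ to $v$ with signs $(\sigma,\sigma')$} is a path from
$u+\sigma t$ to $v+\sigma't'$ that avoids $u+\sigma A^\circ$ and
$v+\sigma'(A')^\circ$. Let $G(x)=G_\lambda(x)$ be the sum, over the four pairs of
signs, of the weight of the pieces from $0$ to $x$. Define $m$ and $F$ as in
Lemma~\ref{lem:sampler}. The map $x\mapsto-x$ permutes the wires, so $G$ is even.
Moreover,
\begin{equation}\label{eq:GH}
G(x)\le\sum_{\sigma,\sigma'}H(x+\sigma't'-\sigma t),\qquad\text{so that}\qquad m\le4h .
\end{equation}

The regularity required in Lemma~\ref{lem:sampler} follows from (F1). For the
walk, use $N(\pi)\le|\pi|$. For percolation, condition on the edges. The
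existence of a valid piece then depends only on the marks of the wires in the
cluster of its starting point, and there are at most four of these per vertex.

Finally, let $H_j(y)$ be the weight of the paths from $0$ to $y$ that avoid
$R\setminus\Lambda_j$ and $y+(R'\setminus\Lambda_j)$. All that we need from the
two models is collected in the next lemma.

\begin{lemma}\label{lem:estimates}
There is $\lambda_1>0$, independent of $p$, such that the following hold for
$0\le\lambda\le\lambda_1$.
\begin{enumerate}[(a)]
\item The paths from $0$ to $y$ that visit $v$ have weight at most
\[
\min\{H(v)\tau(y-v),\ \tau(v)H(y-v)\}.
\]
Also $H(x)\le\sum_{|y|_1=r}H(y)H(x-y)$ whenever $|x|_1>r\ge1$.
\item For $j\in\{k,n\}$ and $\|y\|>2(j+n+1)$ we have $H_j(y)\le K_jG(y+t-t')$,
where $K_j$ depends only on $j$, $d$ and the model.
\item $-G'\le\kappa\,G*G$.
\item $-m'\ge\kappa(1-C\lambda)\big(m^2-100d\,\alpha h^2-Ch\big)$.
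\end{enumerate}
\end{lemma}

Before proving the lemma, we deduce the theorems from it.

\begin{proof}[Proof of Theorem~\ref{thm:diffusive}]
We first compare $h$ with $m$. By part (a),
\[
H(y)\le H_k(y)+\sum_{v\in R\setminus\Lambda_k}\tau(v)H(y-v)
+\sum_{v\in R'\setminus\Lambda_k}H(y+v)\tau(v).
\]
Sum over $y$, and use part (b) and Lemma~\ref{lem:arms}(ii). With $K=K_k$, this
gives $h\le Km+C+h/4$. As $h$ is finite,
\begin{equation}\label{eq:hm}
h\le2Km+C .
\end{equation}

Choose $\eps\in(0,1)$ with $(1+\eps)/(1-\eps)\le1+\delta$. Since $K$ does not
depend on $\alpha$, we may now fix $\alpha$ so that $900dK^2\alpha\le\eps/3$. If
$m$ is large, then $h\le3Km$ by \eqref{eq:hm}. Hence part (d) gives
\eqref{eq:lower} on $[0,\lambda_0]$, for some $m_*$ and
$\lambda_0\in(0,\lambda_1]$ independent of $p$. Part (c) is \eqref{eq:upper}, so
Lemma~\ref{lem:sampler} applies.

Its first conclusion and \eqref{eq:hm} show that $h\le C$ at $\lambda=\lambda_0$.
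At this value of $\lambda$ there is therefore an integer $r$ with
$1\le r\le2C+1$ and $\sum_{|y|_1=r}H(y)\le1/2$. Iterating the second inequality
in (a) gives $H(x)\le2^{-i}\|\tau\|_2$ for $|x|_1>ir$. By \eqref{eq:GH},
$F(\lambda_0)$ is bounded uniformly in $p$.

Since $m(0)\le4\chi(p)$ and $\chi(p)\ge1$, the second conclusion of
Lemma~\ref{lem:sampler} now gives $F(0)\le C\chi(p)^{2/(1-\eps)}$. Both $R$ and
$R'$ lie in $\Lambda_n$, so $H_n=\tau_p$ when $\lambda=0$. Part (b) with $j=n$
then yields
\[
\sum_y|y|^2\tau_p(y)\le C\big(F(0)+m(0)+1\big)\le C\chi(p)^{2/(1-\eps)} .
\]
Dividing by $\chi(p)$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In each case $3\le d<2s$. Choose $\delta>0$ with $d(1+\delta)<2s$. If $D(0)$ were
finite, Lemma~\ref{lem:separate} and Theorem~\ref{thm:diffusive} would give
\[
\chi(p)^s\le C\chi(p)^{d(1+\delta)/2}\qquad\text{for }p_c/2\le p<p_c .
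\]
This is impossible, because $\chi(p)\to\infty$ as $p\uparrow p_c$.
\end{proof}

\subsection{Self-avoiding walk}\label{sec:saw}

We begin with the simpler model. The surgery in part (b) and the error estimates
in part (d) will be reused for percolation.

\begin{proof}[Proof of Lemma~\ref{lem:estimates} for self-avoiding walk]
(a) If a path $\pi$ is split at a vertex into $\pi_1$ and $\pi_2$, then
$N(\pi)\ge N(\pi_1)+N(\pi_2)$. Split at $v$ for the first claim, and at the first
vertex with $|y|_1=r$ for the second.

(b) Let $\pi$ be a path counted by $H_j(y)$. Let $u$ be its last vertex in
$\Lambda_{j+1}$, and let $v$ be the first later vertex in $y+\Lambda_{j+1}$. Then
$\|u\|=\|v-y\|=j+1$, so $u\notin R$ and $v\notin y+R'$.

Replace the part of $\pi$ before $u$ by a fixed path from $0$ to $u$ in
$\Lambda_{j+1}\setminus R$. Replace the part after $v$ by a fixed path from $v$
to $y$ in $y+(\Lambda_{j+1}\setminus R')$. Such paths exist by
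Lemma~\ref{lem:arms}(ii). The result $\tilde\pi$ is self-avoiding. It avoids $R$
and $y+R'$, because $\|y\|>2(j+n+1)$. Its translate by $t$ is thus a piece from
$0$ to $y+t-t'$ with signs $(+,+)$.

The path $\tilde\pi$ determines $u$, $v$ and the part of $\pi$ between them. The
possible discarded ends have total weight at most
$\tau(u)\tau(y-v)\le\|\tau\|_2^2$. We added at most $2|\Lambda_{j+1}|$ edges.
Each creates at most one wire, so it multiplies the weight by at least
$p(1-\lambda)\ge p_c/4$. We may take
$K_j=\|\tau\|_2^2\,(4/p_c)^{2|\Lambda_{j+1}|}$.

(c) The quantity $-G'(x)$ is the sum of $p^{|\pi|}(1-\lambda)^{N(\pi)-1}$ over
signs $(\sigma_0,\sigma_3)$, pieces $\pi$ from $0$ to $x$ with these signs, and
wires $w$ contained in $\pi$. Let $w$ have center $c$, incoming arm
$I=c+\sigma_1A'$ and outgoing arm $O=c+\sigma_2A$. Write $\pi=\pi_1w\pi_2$. Then
$\pi_1$ is a piece from $0$ to $c$ with signs $(\sigma_0,\sigma_1)$, and $\pi_2$
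is a piece from $c$ to $x$ with signs $(\sigma_2,\sigma_3)$. Since
$N(\pi)-1\ge N(\pi_1)+N(\pi_2)$, the claim follows.

(d) Conversely, take any such pieces $\pi_1,\pi_2$. Summed over $c$, $x$ and the
$16$ choices of signs, these pairs have product weight $m^2$. Denote the ends of
the three parts by
\[
u_0=\sigma_0t,\qquad a=c+\sigma_1t',\qquad b=c+\sigma_2t,\qquad u_1=x+\sigma_3t'.
\]
The concatenation $\pi=\pi_1w\pi_2$ is a piece from $0$ to $x$ unless one of the
following occurs:
\begin{enumerate}[(B1)]
\item $\|c\|\le2n$ or $\|x-c\|\le2n$;
\item $\pi_1$ meets $O$, or $\pi_2$ meets $I$;
\item $\pi_1$ meets $x+\sigma_3A'$, or $\pi_2$ meets $\sigma_0A$;
\item $\pi_1$ meets $\pi_2$.
\end{enumerate}
We fix the signs and bound the weight of each case, summed over $c$ and $x$.

Case (B1) has weight at most $Ch$. By part (a) and Lemma~\ref{lem:arms}(iii), the
first alternative in (B2) has weight at most
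\[
\sum_{o\in\sigma_2A}\tau(\sigma_1t'-o)\sum_cH(c+o-u_0)\sum_xH(u_1-b)\le\alpha h^2 .
\]
The first alternative in (B3) has weight at most
\[
\sum_{o\in\sigma_3A'}\sum_{c,x}H(x+o-u_0)\,\tau(a-x-o)\,H(u_1-b)
\le(n+1)\|\tau\|_2^2\,h .
\]
Here the last two factors depend only on $x-c$. We summed the first factor with
$x-c$ fixed, and then used Cauchy--Schwarz. The second alternatives in (B2) and
(B3) obey the same bounds, by the other half of the minimum in (a). Case (B4) has
weight at most
\[
\sum_{c,x,v}H(v-u_0)\tau(a-v)\tau(v-b)H(u_1-v)
=h^2D(\sigma_1t'-\sigma_2t)\le\alpha h^2 .
\]

For every remaining pair, $N(\pi)-1\le N(\pi_1)+N(\pi_2)+4n$. Therefore
\[
-m'\ge\kappa(1-\lambda)^{4n}\big(m^2-48\alpha h^2-Ch\big)_+ ,
\]
which implies (d) for small $\lambda_1$.
\end{proof}

\subsection{Percolation}

A cluster may contain many paths, so products of weights must now be replaced by
the inequalities in (F3). We regard the states ``open'' and ``unmarked'' as the
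value $1$. The validity of a given path is then an increasing event. A
\emph{witness} for it consists of the edges of the path together with, for each
wire that the path contains, either the fact that the wire is unmarked or one
open side edge. Every edge in such a witness is open. It has an endpoint on the
path other than the last vertex, and also an endpoint on the path other than the
first. Subpaths of valid paths are valid.

\begin{lemma}\label{lem:chord}
Among the valid paths with given ends that avoid a given set, let $\pi$ be a
shortest one. Then any two edge-disjoint subpaths of $\pi$ have disjoint
witnesses.
\end{lemma}

\begin{proof}
No wire lies in both subpaths. An edge common to the two witnesses would be an
open edge $uv$ joining nonconsecutive vertices of $\pi$, with $u$ before $v$,
say. Use this edge to shorten $\pi$. A wire of the new path that does not use
$uv$ is contained in $\pi$, so it is not blocked. A wire that uses $uv$ has $u$
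or $v$ in its interior. The edge of $\pi$ leaving $u$, or the one entering $v$,
is then an open side edge, so this wire is not bare. The shorter path is
therefore valid, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:estimates} for percolation]
(a) Split a valid path at $v$. The edges of either part are disjoint from a
witness for the other part, so the BK inequality gives the first claim. For the
second, split a shortest valid path at its first vertex with $|y|_1=r$, and use
Lemma~\ref{lem:chord} and the BK inequality.

(b) Consider the increasing event that all edges inside $\Lambda_{j+1}$ and
$y+\Lambda_{j+1}$ are open, and all wires meeting these boxes are unmarked. If
$\lambda_1$ is small enough, its probability is at least
\[
K_j^{-1}=\tfrac12\,(p_c/2)^{2d|\Lambda_{j+1}|}.
\]
On this event, the surgery of Section~\ref{sec:saw} turns a valid path $\pi$ into
a valid path $\tilde\pi$. Indeed, every wire of $\tilde\pi$ either is contained
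in $\pi$ or meets one of the boxes. The Harris inequality gives the claim.

(c) We keep the notation of Section~\ref{sec:saw}. Fix $x,\sigma_0,\sigma_3$. Call
a wire $w$ \emph{pivotal} if a valid piece from $0$ to $x$ with these signs
exists when $w$ is unmarked, but not when $w$ is marked. By Russo's formula,
\begin{equation}\label{eq:russo}
-G'(x)=\sum_{\sigma_0,\sigma_3}\sum_w\Prob{w\text{ is pivotal}} .
\end{equation}

Suppose $w$ is pivotal, and let $Z$ be its interior. Then $w$ is bare. Unmark it
and take a shortest valid piece, which must have the form $\pi_1w\pi_2$. By
Lemma~\ref{lem:chord}, the pieces $\pi_1$ and $\pi_2$ have disjoint witnesses.
These witnesses do not involve the mark of $w$. They also use no edge with an
endpoint in $Z$, since the only such open edges belong to $w$.

The existence of two witnesses with these properties is independent of the event
that $w$ is bare. By the BK inequality, $\Prob{w\text{ is pivotal}}$ is at most
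$\kappa$ times the product of the weights of the two families of pieces. Summing
in \eqref{eq:russo} proves (c).

(d) Fix $c$, $x$ and the four signs, with (B1) false. Take two independent copies
of the edges and marks. Let $\C$ be the set of vertices joined to $a$ by paths
that are open in the first copy and avoid $Z$. Form a third configuration as
follows.
\begin{itemize}
\item Set the edges with an endpoint in $Z$ so that $w$ is bare.
\item Take the other edges with an endpoint in $\C$ from the first copy, and all
remaining edges from the second.
\item Take the marks of the wires lying in $\C$ from the first copy, and all
other marks from the second.
\end{itemize}
The event $\{\C=U\}$ depends only on the edges of the first copy that have an
endpoint in $U$ and none in $Z$. Hence the third configuration has the original
law conditioned on $w$ being bare.

Let $E$ be the event that there are valid pieces $\pi_1$ from $0$ to $c$ in the
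first copy and $\pi_2$ from $c$ to $x$ in the second, with the chosen signs, such
that (B2) and (B3) are false and no vertex of $\pi_2$ is in or adjacent to $\C$.
Let $E'$ be the event that, in both copies, every wire with a vertex in or
adjacent to $Z$ is unmarked. Given the edges of both copies, $E$ and $E'$ are
increasing. So the Harris inequality gives
$\Prob{E\cap E'}\ge(1-C\lambda)\Prob{E}$.

We claim that on $E\cap E'$ the wire $w$ is pivotal in the third configuration.
Both $\pi_1$ and $\pi_2$ avoid $Z$. The first lies in $\C$ and the second is
disjoint from $\C$. So $\pi=\pi_1w\pi_2$ is a piece from $0$ to $x$, and it is
open. A wire of $\pi$ with a vertex in or adjacent to $Z$ is unmarked. Any other
wire of $\pi$ lies in $\pi_1$ or $\pi_2$. Its edges, side edges and mark all come
from the corresponding copy, so it is not blocked. Thus $\pi$ is valid.

On the other hand $b\notin\C$, so the only open edge leaving $\C$ is the first
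edge of $w$. Since $w$ is bare, every open path from $u_0\in\C$ to
$u_1\notin\C\cup Z$ contains $w$. This proves the claim, and hence
\begin{equation}\label{eq:piv}
\Prob{w\text{ is pivotal}}\ge\kappa(1-C\lambda)\Prob{E}.
\end{equation}

It remains to sum $\Prob{E}$. Summed over all $c$, $x$ and signs, the probability
that both copies contain valid pieces is $m^2$. The bounds on (B1), (B2) and (B3)
in Section~\ref{sec:saw} used only part (a) and the product form of the weight,
so they still apply.

The only other way for $E$ to fail is that $\pi_2$ visits $v+e$, for some
$v\in\C$ and $|e|\le1$. In the first copy, $v$ is then joined to a vertex $y$ of
$\pi_1$ by an open path, possibly trivial, that meets $\pi_1$ only at $y$. This
path, the part of $\pi_1$ after $y$, and a witness for the part of $\pi_1$ before
$y$ are disjoint. Apply the BK inequality in the first copy and part (a) in the
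second. For fixed signs, this case contributes at most
\begin{align*}
&\sum_{|e|\le1}\ \sum_{c,x,y,v}
H(y-u_0)\,\tau(a-y)\,\tau(v-y)\,\tau(v+e-b)\,H(u_1-v-e)\\
&\qquad=h^2\sum_{|e|\le1}D(\sigma_1t'-\sigma_2t+e)\ \le\ (2d+1)\alpha h^2 .
\end{align*}

Altogether, the sum of $\Prob{E}$ is at least $m^2-16(2d+3)\alpha h^2-Ch$. Since
$16(2d+3)\le100d$, part (d) follows from \eqref{eq:russo} and \eqref{eq:piv}.
This finishes the proof of the lemma, and with it the proofs of
Theorems~\ref{thm:main} and~\ref{thm:diffusive}.
\end{proof}

\end{document}
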